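\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\bC}{\mathbf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dm}{\,\mathrm d\mathfrak m}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ent}{Ent}

\title{On the rigidity of Simons cylinders\\ and the logarithmic convergence of mean curvature flow}
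\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we study mean curvature flow near $\cC\times\R^k$, where $\cC\subset\R^8$ is the cone over $S^3\times S^3$ or $S^2\times S^4$. These are the only area-minimizing quadratic cones whose cylinders carry resonant Jacobi fields. We prove that the cylinder is rigid among self-shrinkers and unique as a multiplicity-one tangent flow. The rescaled flow converges either exponentially or at the exact rate $\tau^{-3}$. We show that the slow rate occurs, by constructing a minimal hypersurface in $\R^{10}$ that approaches its tangent cone like $|\log\rho|^{-3}$. The proof combines an obstruction of order $4/3$, concentrated on the singular axis, with contraction and extension estimates.
\end{abstract}

\tableofcontents

\section{Introduction}

A self-shrinker is an integral $m$-varifold in $\R^{m+1}$ whose generalized mean curvature satisfies
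\[
\mathbf H+\tfrac12X^\perp=0.
\]
Every tangent flow of a mean curvature flow is generated by a self-shrinker. It is a basic question whether the tangent flow depends on the sequence of rescalings.

In the multiplicity-one case, uniqueness was proved by Schulze \cite{Sch} for closed shrinkers, by Colding--Minicozzi \cite{CM} for round cylinders, and by Chodosh--Schulze \cite{CS} for asymptotically conical shrinkers. The shrinker may itself be singular. The simplest examples are the quadratic minimal cones
\[
\cC_{p,q}=\{(x',x'')\in\R^{p+1}\times\R^{q+1}: q|x'|^2=p|x''|^2\}
\]
and their products with $\R^k$. Vel\'azquez \cite{Vel} constructed smooth flows whose tangent flow is $\cC_{p,p}$, for any $p\ge3$. Recently, Fang--Han \cite{FH} proved the uniqueness of $\cC_{p,q}\times\R^k$ as a tangent flow of smooth flows when $p+q\ge7$, with exponential decay of the Gaussian area excess.

Two area-minimizing quadratic cones remain, namely $\cC_{3,3}$ and $\cC_{2,4}$. They violate the nonresonance hypothesis of \cite{FH}, because their cylinders carry Jacobi fields of degree one that blow up along the axis. They are also the only known singular minimizing hypercones in $\R^8$, so their cylinders are the known models for the top singular stratum of a minimizing hypersurface.

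The same exception appears in the stationary problem. Simon's uniqueness theorem \cite{Sim} covers the quadratic cones with $p+q\ge7$. The tangent cone $\cC_{3,3}\times\R$ was treated by Sz\'ekelyhidi \cite{Sze}, and $\cC_{2,4}\times\R$ by Firester--Tsiamis--Wang \cite{FTW}. For $\cC_{3,3}\times\R^k$, uniqueness and isolation among minimal cones were obtained very recently by Lihn \cite{Lihn}. See also \cite{Cyl} for the stationary problem at singular points and at infinity.

In this paper, we solve the parabolic problem for both cones. Throughout,
\[
(p,q)\in\{(3,3),(2,4)\},\qquad k\ge1,\qquad m=7+k,\qquad \cC=\cC_{p,q},\qquad \bC=\cC\times\R^k,
\]
and $X=(x,y)\in\R^8\times\R^k$. We write $|\bC|$ for the multiplicity-one varifold. Our first result is the rigidity of the cylinder.

\begin{thm}\label{thm:A}
Every self-shrinker that is sufficiently close to $|\bC|$ in the varifold topology is a rotation of $|\bC|$.
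\end{thm}

We work with unit-regular integral Brakke flows $(\mu_t)$, that is, flows which are smooth near each point of Gaussian density one. This class contains smooth embedded flows and, by Allard's theorem, stationary integral varifolds. Let $M_\tau$ be the slice of the space-time support at $t=-e^{-\tau}$, dilated by $e^{\tau/2}$, and set
\[
d(\tau)=\sup\{\dist(X,\bC): X\in M_\tau,\ |x|\ge1,\ |X|\le2\}.
\]

\begin{thm}[Main Theorem]\label{thm:B}
Let $(\mu_t)_{t_*<t<0}$ be a unit-regular integral Brakke flow in a neighborhood of $0\in\R^{m+1}$. If one tangent flow at $(0,0)$ is the static flow $|\bC|$, then every tangent flow at $(0,0)$ is $|\bC|$. Moreover, there is $C>0$ such that one of the following holds for all large $\tau$:
\[
\textup{(i)}\quad d(\tau)\le Ce^{-\tau/6};\qquad\qquad
\textup{(ii)}\quad C^{-1}\tau^{-3}\le d(\tau)\le C\tau^{-3}.
\]
\end{thm}

Together with \cite[Corollary 1.2]{FH}, this completes the following statement.

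\begin{cor}
For a smooth closed embedded mean curvature flow, a multiplicity-one tangent flow that is a cylinder over an area-minimizing quadratic cone is unique.
\end{cor}

Alternative (ii) has no counterpart for $p+q\ge7$. Our next result shows that it occurs, even for a static flow.

\begin{thm}[Optimality of the rate]\label{thm:C}
Let $p=q=3$ and $k\ge2$. There is a stationary integral $m$-varifold in the unit ball of $\R^{m+1}$ with tangent cone $|\bC|$ at $0$ for which \textup{(ii)} holds. Thus its normalized distance to $\bC$ at scale $\rho$ is comparable to $|\log\rho|^{-3}$.
\end{thm}

Adams--Simon \cite{AS} constructed logarithmic convergence to cones with a smooth non-integrable link. Sz\'ekelyhidi \cite{Sze} constructed logarithmic perturbations of $\cC_{3,3}\times\R$ on long finite annuli. We know of no earlier Euclidean minimal hypersurface that converges logarithmically to a cylindrical cone all the way to the singular point. We do not determine whether our example is area-minimizing, nor whether (ii) occurs at the first singular time of a smooth flow.

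The method also applies at infinity, where only exponential convergence is possible.

\begin{thm}\label{thm:D}
Let $(\mu_t)_{t<0}$ be an ancient unit-regular integral Brakke flow in $\R^{m+1}$ with bounded area ratios, translated so that $(0,0)$ lies in the closure of its support. If one tangent flow at $-\infty$ is $|\bC|$, then all are, and $d(\tau)\le Ce^{\tau/3}$ as $\tau\to-\infty$.
\end{thm}

Our strategy is taken from the work of Li--Zhang \cite{LZ} on Ricci shrinkers $N\times\R^k$. They test the equation against explicit elements of the Gaussian kernel to obtain a rigidity inequality. They then combine it with the contraction and extension method of Colding--Ilmanen--Minicozzi \cite{CIM}. We describe the form these two steps take on a singular cylinder.

(I) Rigidity inequality of fractional order.

Modulo rotations, the kernel consists of cubic caloric polynomials divided by $|x|^2$. The obstruction does not come from a Taylor coefficient of the equation. For a deformation of size $\ep$, the flow is modeled on a Hardt--Simon leaf at distance $\ep^{1/3}$ from the axis, and this leaf emits a flux of size $\ep^{4/3}$ (Theorem \ref{thm:obs}). The order $4/3$, and its relation to the expansion of the leaves, were discovered by Sz\'ekelyhidi \cite{Sze}. We compute the flux on the flow itself, so no approximate solutions are needed. The resulting inequality for the neutral modes (Proposition \ref{prop:step}) is analyzed in the manner of Merle--Zaag \cite{MZ}.

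(II) Extension and contraction.

Following \cite{SS,ES,Sze}, we measure the distance to $\bC$ by means of the Hardt--Simon foliation. A single barrier extends a weighted bound forward in time and improves it far from the origin (Proposition \ref{prop:ext}). A blow-up argument shows that the linearization is accurate up to the axis (Proposition \ref{prop:axis}). This step uses an elementary Liouville argument, related to the stationary theorem of Edelen--Sz\'ekelyhidi \cite{ESz}. The two estimates together give the contraction (Corollary \ref{cor:con}).

For Theorem \ref{thm:C}, we impose a symmetry that removes all unstable modes. We then use positivity in a wedge to rule out exponential decay.

This paper is organized as follows. Section 2 describes the foliation and the linearized flow. Section 3 proves the extension and contraction estimates, and Section 4 the rigidity inequality. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:D} are proved in Section 5, and Theorem \ref{thm:C} in Section 6.

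\section{The foliation and the linearized flow}

Write $r=|x|$, $|x'|=r\cos\varphi$ and $|x''|=r\sin\varphi$. Then $\cC=\{\varphi=\varphi_0\}$, where $\cos^2\varphi_0=p/6$, and its link is $\Sigma=S^p(\sqrt{p/6})\times S^q(\sqrt{q/6})$. Put
\[
\vartheta=\varphi_0-\varphi,\qquad V=r^3\vartheta,\qquad W=(1+|X|^2)^2.
\]
Near the regular part of $\bC$ we use the coordinates $(r,\omega,y,\vartheta)$, with $\omega\in\Sigma$. The \emph{graph} of a function $v$ on $\bC$ is the set $\{V=v(r,\omega,y)\}$. The projection of a graph to $\bC$ preserves $r$ and $y$. We write $A\simeq B$ if $C^{-1}B\le A\le CB$. The density $\Theta=|\Sigma|/|S^6|$ of $\bC$ equals $15\pi/32$ or $40/27$, so $\Theta<3/2$.

We recall the following facts about the Hardt--Simon leaves.

\begin{lem}[\cite{BDG,HS,Sze,FTW}]\label{lem:leaf}
Each region $\{\pm\vartheta>0\}\subset\R^8$ contains a smooth $O(p+1)\times O(q+1)$-invariant minimal hypersurface $H_\pm$ which meets every ray from the origin in that region once, transversally. After a dilation, $H_\pm$ is given for large $r$ by
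\[
\pm\vartheta=r^{-3}-b_\pm r^{-4}+O(r^{-5}),
\]
and this expansion may be differentiated twice. Moreover,
\begin{equation}\label{eq:b}
b_++b_->0.
\end{equation}
\end{lem}

Inequality \eqref{eq:b} is proved in \cite[Section 3.1]{Sze} for $\cC_{3,3}$ and in \cite[Proposition 1]{FTW} for $\cC_{2,4}$. These papers use the opposite sign for $b_\pm$. They also use normal graphs, which changes $\vartheta$ only by $O(r^{-9})$.

Let $T(x)$ be the function, homogeneous of degree $3$, which equals $\pm1$ on $H_\pm$ and $0$ on $\cC$. Its level sets $H_a=\{T=a\}$ are minimal. We regard $T$ also as a function of $X$. Put
\[
\beta(a)=b_\pm|a|^{1/3}a\qquad\text{for }\pm a\ge0.
\]
By scaling, $H_a\cap\{r\ge C|a|^{1/3}\}$ is the graph of a function $V_a(r)$ with
\begin{equation}\label{eq:flux}
r^2V_a'(r)=\beta(a)+O(|a|^{5/3}r^{-1}).
\end{equation}

\begin{lem}\label{lem:T}
The function $T$ is $C^1$, smooth off $\cC$, and satisfies
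\[
|\na T|\simeq r^2,\qquad |T|\simeq|V|,\qquad |T-V|\le C|V|^{4/3}r^{-1}.
\]
Let $x\notin\cC$ and $n=\na T/|\na T|$. Write a unit vector of $\R^{m+1}$ as $\nu=cn+w+w'$, where $w\in\R^8$ is orthogonal to $n$ and $w'\in\R^k$. Then
\begin{equation}\label{eq:trace}
|\tr_{\nu^\perp}D^2T|\le C\big((1-c^2)r^3|T|^{-2/3}+r|w|\big).
\end{equation}
\end{lem}

\begin{proof}
By homogeneity and transversality, it suffices to work near $\cC$. There $T=r^3f(\vartheta)$. Inverting the expansion in Lemma \ref{lem:leaf} gives $f=\vartheta+O(|\vartheta|^{4/3})$, $f'=1+O(|\vartheta|^{1/3})$ and $f''=O(|\vartheta|^{-2/3})$. This proves the first assertions and shows that
\[
D^2T=r^3f''\,\na\vartheta\otimes\na\vartheta+O(r).
\]
Since $\na T\cdot w=0$, we have $|\na\vartheta\cdot w|\le C|\vartheta||w|/r$. Hence $|D^2T(w,\cdot)|\le Cr|w|$ and $|T_{nn}|\le Cr^3|T|^{-2/3}$. Minimality of the leaves means that $\Delta T=T_{nn}$. Therefore
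\[
\tr_{\nu^\perp}D^2T=(1-c^2)T_{nn}-2cT_{nw}-T_{ww},
\]
and \eqref{eq:trace} follows.
\end{proof}

Next, we prove a maximum principle for $T$ that is unaffected by the vertex.

\begin{lem}\label{lem:mp}
Let $K_0\subset K\subset\R^8$ be nonempty compact sets with the following property: if a function $\phi$ attains its maximum over $K$ at $x\notin K_0$, is smooth near $x$, and has $\na\phi(x)\neq0$, then $\tr_{\na\phi^\perp}D^2\phi(x)\le0$. Then $\max_KT=\max_{K_0}T$ and $\min_KT=\min_{K_0}T$.
\end{lem}

\begin{proof}
Suppose $\max_KT>\max_{K_0}T$. If $\max_KT=0$, a suitable small translation of $K$ and $K_0$ makes this maximum positive and keeps the strict inequality. So we may assume $\max_KT\ne0$.

Fix $\kappa>2$. For small $\delta>0$, the function $\phi=T+\delta r^\kappa$ attains its maximum over $K$ at a point outside $K_0$. This point stays at a definite distance from $\cC$ as $\delta\to0$. Let $s$ be the length of the component of $\na r$ tangent to the leaf there. For $\nu=\na\phi/|\na\phi|$ we have $1-c^2=O(\delta^2)$ and $|w|\le C\delta\kappa r^{\kappa-3}s$. By \eqref{eq:trace},
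\[
\tr_{\nu^\perp}D^2\phi\ge\delta\kappa r^{\kappa-2}\big(7+(\kappa-2)s^2-Cs\big)-O(\delta^2),
\]
where $C$ does not depend on $\kappa$. The right side is positive if $\kappa$ is large and then $\delta$ is small. This is a contradiction. The same argument applies to $-T$.
\end{proof}

We now turn to the linearized flow. By scaling and translation invariance, the graph of $v=r^3\vartheta$ moves by mean curvature if and only if $r^2\vartheta_t$ is a certain smooth function of $(\omega,\vartheta,r\na\vartheta,r^2\na^2\vartheta)$. The linearization is $u_t=\Delta_{\bC}u+6r^{-2}u$ for $u=r\vartheta=r^{-2}v$. Thus
\begin{equation}\label{eq:mcf}
v_t=\cL_0v+\cN(v),\qquad \cL_0=\partial_r^2+\frac2r\partial_r+\frac1{r^2}\Delta_\Sigma+\Delta_y.
\end{equation}
With $[v]=|v|+r|\na v|+r^2|\na^2v|$, we have
\begin{equation}\label{eq:N}
|\cN(v)|\le Cr^{-5}[v]^2\qquad\text{whenever $r^{-3}[v]$ is small.}
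\end{equation}
On functions of $(r,y)$, the operator $\cL_0$ is the Laplacian of $\R^3\times\R^k$. In the rescaled variables, \eqref{eq:mcf} becomes
\begin{equation}\label{eq:rmcf}
v_\tau=\cL v+\tfrac32v+\cN(v),\qquad \cL=\cL_0-\tfrac12X\cdot\na.
\end{equation}
The operator $\cL$ is symmetric with respect to the measure $\mathrm d\mathfrak m=r^2e^{-|X|^2/4}\dd r\dd\omega\dd y$. We denote the corresponding inner product and norm by $\la\cdot,\cdot\ra$ and $\|\cdot\|$.

The space $L^2(\mathfrak m)$ has an orthogonal basis of functions
\[
\xi=r^\sigma\phi(\omega)\,L_i^{(\sigma+1/2)}(r^2/4)\,h(y),\qquad \cL\xi=-\tfrac d2\xi,\qquad d=\sigma+2i+\deg h.
\]
Here $-\Delta_\Sigma\phi=\sigma(\sigma+1)\phi$ with $\sigma\ge0$, the $L_i^{(\cdot)}$ are Laguerre polynomials, and $h$ is a Hermite polynomial. Let $\cV_d$ be the span of the basis elements with a given $d$.

The eigenvalues of $-\Delta_\Sigma$ are $6i(i+p-1)/p+6j(j+q-1)/q$ for integers $i,j\ge0$. The first three are $0,6,12$, and all others are at least $15$. Hence $\sigma\in\{0,2,3\}$ or $\sigma>10/3$, and consequently
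\begin{equation}\label{eq:gap}
d\in\{0,1,2,3\}\quad\text{or}\quad d>10/3.
\end{equation}
Put $\cV_+=\cV_0\oplus\cV_1\oplus\cV_2$ and $\cV=\cV_+\oplus\cV_3$. The kernel of $\cL+3/2$ splits orthogonally as $\cV_3=\cR\oplus\cK$, as follows.

The space $\cR$ consists of the modes with $\sigma=2$ or $3$. It is spanned by $r^2\omega_ly_j$ and $r^3\omega'_l\omega''_j$. These are exactly the rotation fields
\[
v_J=r^2\,n\cdot JX,\qquad J\in\mathfrak{so}(m+1).
\]
The map $J\mapsto v_J$ is an isomorphism onto $\cR$ from the orthogonal complement $\mathfrak p$ of the Lie algebra of the stabilizer of $\bC$.

The space $\cK$ consists of the modes with $\sigma=0$. These are the functions
\[
\xi=P(y)-\Delta P(y)+(r^2-6)\,l(y),
\]
where $P$ is a cubic form and $l$ is a linear form.

Every $\xi\in\cV$ has a trace $\xi(0,y)$ on the axis, which vanishes for $\xi\in\cR$. For $0\neq\xi\in\cK$, the trace $P-\Delta P-6l$ is odd and nonzero. Therefore \eqref{eq:b} gives
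\begin{equation}\label{eq:pos}
\int_{\R^k}\beta(\xi(0,y))\,\xi(0,y)\,e^{-|y|^2/4}\dd y
=\frac{b_++b_-}{2}\int_{\R^k}|\xi(0,y)|^{7/3}e^{-|y|^2/4}\dd y>0 .
\end{equation}

\begin{lem}\label{lem:lin}
Let $v$ solve $v_\tau=\cL v+\frac32v$ on the regular part of $\bC$, for $\tau$ in an open interval $I$. Suppose that $|v|/W$ is bounded on compact time intervals.
\begin{enumerate}
\item[\textup{(a)}] $v$ extends continuously to the axis.
\item[\textup{(b)}] For $\xi\in\cV_d$, the function $e^{(d-3)\tau/2}\la v,\xi\ra$ is constant.
\item[\textup{(c)}] If $I=\R$ and $|v|\le Ce^{-\tau/6}W$ for $\tau\le0$, then $v(\tau)\in\cV$ for all $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We use the unrescaled equation $v_t=\cL_0v$. The average $v_0$ of $v$ over $\Sigma$ is a locally bounded caloric function on $(\R^3\setminus\{0\})\times\R^k$, so it extends smoothly. The function $g=\int_\Sigma(v-v_0)^2$ satisfies $g_t\le\cL_0g-12r^{-2}g$. For $t\le t_0$ and any $\delta>0$, the function
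\[
C\big((k+1)r^2+|y-y_0|^2+t_0-t\big)+\delta r^{-1}
\]
is a supersolution. Comparing on a fixed parabolic cylinder and letting $\delta\to0$, we get $g(r,y_0,t_0)\le Cr^2$, locally uniformly in $(y_0,t_0)$. Interior estimates at scale $r$ then give $|v-v_0|\le Cr$.

(b) Test the equation against $\xi$, cut off at $r\simeq s$ and at large $|X|$. The inner cutoff contributes $O(s^{-2}\cdot s^3)$, and the Gaussian weight controls the outer one.

(c) If $d>10/3$, the growth bound forces the constant in (b) to vanish. Now apply \eqref{eq:gap}.
\end{proof}

\section{Extension and contraction estimates}

We use the following standard properties of integral Brakke flows. The word \emph{support} always refers to the space-time support.
\begin{itemize}
\item[(B1)] Flows with locally uniform area bounds subconverge to an integral Brakke flow \cite{Ilm}. By the monotonicity formula, the supports converge locally in the Hausdorff sense, and each point of the support is a limit of points of the support at earlier times.
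\item[(B2)] Suppose that the restriction of a smooth function $\phi$ to the part of the support in $\{t\le t_0\}$ has a local maximum at $(X_0,t_0)$, and that $\na\phi\ne0$ there. Then $\phi_t\ge\tr_{\na\phi^\perp}D^2\phi$ at that point \cite{Ilm,HW}.
\item[(B3)] If unit-regular flows converge to a flow that has Gaussian density one at an interior point, then the convergence is smooth near that point \cite{Whi,SW}.
\end{itemize}
The entropy of a measure is
\[
\Ent(\mu)=\sup_{X_0,\,s>0}\,(4\pi s)^{-m/2}\int e^{-|X-X_0|^2/4s}\dd\mu .
\]

\begin{defn}
A unit-regular integral Brakke flow $(\mu_t)_{t_*<t<0}$ in a ball $B_{D_0}$, $0<D_0\le\infty$, is \textbf{admissible} if $\Ent(\mu_t)\le7/4$ for all $t$ and $(0,0)$ lies in the closure of its support. We write $\mu(\tau)$ for the rescaled measures, which live in the ball of radius $D(\tau)=D_0e^{\tau/2}$. For $R\in O(m+1)$, the \textbf{excess} is
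\[
E_R(\tau)=\frac1{D(\tau)}+\sup_{X\in M_\tau}\frac{|T(R^{-1}X)|}{W(X)},\qquad E(\tau)=\min_RE_R(\tau).
\]
\end{defn}

A translation in $\tau$ is a parabolic rescaling, so it preserves admissibility. The excess $E_R$ depends only on the cone $R\bC$. Fix an invariant metric on the orbit of $\bC$. Since $|\na T|\le Cr^2$,
\begin{equation}\label{eq:lip}
|E_R(\tau)-E_{R'}(\tau)|\le C\dist(R\bC,R'\bC).
\end{equation}
Since $|T|/W\le C/|X|$, the excess is small whenever $M_\tau$ is close to $R\bC$ on a large ball. By comparison with shrinking spheres, $M_\tau$ meets $\overline B_{\sqrt{2m}}$ whenever $D(\tau)>\sqrt{2m}$.

\begin{prop}[Extension]\label{prop:ext}
For any admissible flow and any $s\ge0$,
\[
|T(R^{-1}X)|\le CE_R(\tau)\big(e^{3s/2}+e^{-s/2}|X|^4\big)\qquad\text{on }M_{\tau+s}.
\]
In particular, $E_R(\tau+s)\le Ce^{3s/2}E_R(\tau)$.
\end{prop}

\begin{proof}
We may assume that $R=\Id$ and $\tau=0$. Let $\ep>E_{\Id}(0)$. In the unrescaled variables, it suffices to show that $|T|\le C\ep W$ on the support for $-1\le t<0$. Since $|T|\le CW$, we may assume that $\ep$ is small. Put
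\[
a=C_1\ep e^{K(t+1)}W.
\]
Choose $C_1>1$, independently of $\ep$, so that $|T|<a$ whenever $|X|\ge1/(2\ep)$. Note that $1/(2\ep)\le D_0/2$.

Suppose that $T<a$ fails somewhere on the support. By (B1), there is a first time $t_0>-1$ and a point of the support at which $\phi=T-a$ attains the maximum value $0$. At this point $T>0$, so $\phi$ is smooth. Moreover,
\[
a\le Cr^3,\qquad |\na a|+|D^2a|\le Ca,\qquad |\na_xa|\le Cra.
\]
If $\na\phi=0$, then $y=0$, and $3T=x\cdot\na a$ gives $r^2=3$. This contradicts $|\na T|\simeq r^2$ for small $\ep$. So we may put $\nu=\na\phi/|\na\phi|$.

The component of $\na T$ orthogonal to $\nu$ equals that of $\na a$. Hence $1-c^2\le|\na a|^2/|\na T|^2\le Ca^2r^{-4}$. Also,
\[
|w|\le2|\na_xa|/|\na T|\le Ca/r.
\]
Indeed, the first inequality is trivial if $|\na_xa|\ge|\na T|/2$, and otherwise $|\na\phi|\ge|\na T|/2$. Now \eqref{eq:trace} gives
\[
|\tr_{\nu^\perp}D^2T|\le C(a^{4/3}r^{-1}+a)\le Ca.
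\]
By (B2), $-Ka\ge-Ca$, where $C$ does not depend on $K$. This is a contradiction for large $K$. The lower bound for $T$ is proved in the same way.
\end{proof}

\begin{defn}
Let $I$ be an open interval and let $0<\ep_i\to0$. A sequence of admissible flows $\mu^i$ is \textbf{controlled} by $\ep_i$ on $I$ if, for each compact $I'\subset I$ and all large $i$, the flows are defined for $\tau\in I'$ and $\sup_{I'}E^i_{\Id}\le C(I')\ep_i$. We put
\[
\ell_i=\ep_i^{1/3},\qquad L_i=|\log\ep_i|,\qquad \varrho(y)=1+|y|^2.
\]
\end{defn}

In statements about a controlled sequence, the constants may depend on the sequence and on $I'$, but not on $i$. Arguing by contradiction turns such a statement into a uniform one for flows of small excess.

\begin{lem}\label{lem:graph}
For a controlled sequence and a compact interval $I'\subset I$, there is $\Lambda_0$ such that the following holds for large $i$ and $\tau\in I'$. In the region
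\[
U_i=\{|X|<3L_i,\ r>\Lambda_0\ell_i\varrho(y)\},
\]
$\mu^i(\tau)$ is the area measure of the graph of a smooth function $v_i$ over $\bC\cap U_i$. The quantity $r^{-3}[v_i]$ is small, and
\begin{equation}\label{eq:graph}
|v_i|\le C\ep_iW,\qquad [v_i]\le C\ep_i(1+|X|)^6,\qquad |\cN(v_i)|\le C\ep_i^2r^{-5}(1+|X|)^{12}.
\end{equation}
\end{lem}

\begin{proof}
We work on a slightly larger region and time interval. Put $s=\min\{r,1\}$. On $M^i_\tau\cap U_i$ we have $|\vartheta|\le C\ep_iWr^{-3}$, and hence
\[
\dist(X,\bC)\le C(\Lambda_0^{-3}+\ep_iL_i^4)\,s.
\]
Let $\Lambda_0$ and $i$ tend to infinity, and magnify the flow by $1/s$ about such a point. Near the base point, any limit is supported in a smooth static hypersurface. Its multiplicity is at most one because $\Ent<2$. So its Gaussian density at the base point is one, and the convergence is smooth by (B3).

Thus, for large $\Lambda_0$ and $i$, the flow is a small multiplicity-one graph on a parabolic neighborhood of size comparable to $s$ about each such point. The Schauder estimates give $|v_i|+s|\na v_i|+s^2|\na^2v_i|\le C\ep_iW$. Together with \eqref{eq:N}, this proves the stated bounds.

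The projection of $M^i_\tau\cap U_i$ to the connected set $\bC\cap U_i$ is a proper local diffeomorphism, and so a covering. It remains to count the sheets. Any limit of the flows $\mu^i$ is supported in $\bC$. By the constancy theorem, it is an integer multiple of $|\bC|$ at almost every time. The multiple is at most one and is nonincreasing in time. It cannot vanish on an interval, because each $M^i_\tau$ meets $\overline B_{\sqrt{2m}}$. So the limit is $|\bC|$, and by (B3) there is exactly one sheet.
\end{proof}

\begin{lem}\label{lem:two}
For any admissible flow, $\dist(R\bC,R'\bC)\le C(E_R(\tau)+E_{R'}(\tau))$.
\end{lem}

\begin{proof}
We may assume that $R=\Id$ and that the sum $\ep$ of the two excesses is small. By Proposition \ref{prop:ext} and Lemma \ref{lem:graph}, $M_{\tau+1/2}$ contains a graph of size $O(\ep)$ over $Q=\bC\cap\{r\ge1,\ |X|\le2\}$. Hence $|T\circ R'^{-1}|\le C\ep$ on $Q$. This function vanishes on $Q$ only if $R'\bC=\bC$. Its derivative at $R'=\Id$ in a direction $0\ne J\in\mathfrak p$ is $-v_J$, which does not vanish identically on $Q$. The lemma follows by compactness of the orbit.
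\end{proof}

After passing to a subsequence, $v_i/\ep_i$ converges smoothly on the regular part of $\bC$ to a function $v$ satisfying the hypotheses of Lemma \ref{lem:lin}. We call $v$ the \textbf{linearized limit}. We next show that it determines the flow near the axis.

\begin{prop}\label{prop:axis}
Let $v$ be the linearized limit of a controlled sequence.
\begin{enumerate}
\item[\textup{(a)}] If $X_i\in M^i_{\tau_i}$ and $(X_i,\tau_i)\to(X,\tau)$ with $\tau\in I$, then $T(X_i)/\ep_i\to v(X,\tau)$, even if $X$ lies on the axis.
\item[\textup{(b)}] Fix $(y,\tau)$ and put $a=v(0,y,\tau)$. Then $\ep_i^{-1}v_i(\ell_ir,\omega,y,\tau)\to V_a(r)$, locally in $C^1$ on $\{r>\Lambda_0\varrho(y)\}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the unrescaled variables near a point $(0,y_0,t_0)$ of the axis. After a parabolic rescaling, we may assume $t_0=-1$.

\textbf{Step 1: the intermediate region.} Fix a small parabolic cylinder centered at this point. There is $\Lambda_1$ such that, on its part where $r\ge\Lambda_1\ell_i$, the function $w_i=v_i/\ep_i-v$ satisfies
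\[
|w_i|\le C,\qquad |(\partial_t-\cL_0)w_i|\le C\ell_i^3r^{-5}.
\]
Note that $-\cL_0r^{-1/2}=\frac14r^{-5/2}$. Hence, for large $C_2$, the function
\[
h_i=\Big(\max_\omega|w_i|-C_2(\ell_i/r)^{1/2}\Big)_+
\]
vanishes near $r=\Lambda_1\ell_i$ and is a viscosity subsolution of the heat equation in $\R^3\times\R^k$. Extend it by zero to $r\le\Lambda_1\ell_i$. The functions $h_i$ are uniformly bounded and tend to zero off the axis. By the mean value inequality, they tend to zero locally uniformly. Therefore, on a smaller cylinder,
\begin{equation}\label{eq:mid}
|v_i/\ep_i-v|\le C_2(\ell_i/r)^{1/2}+o(1)\qquad\text{for }r\ge\Lambda_1\ell_i .
\end{equation}

\textbf{Step 2: the core.} Let $(y_i,t_i)\to(y_0,t_0)$ and put $a=v(0,y_0,t_0)$. Magnify $\mu^i$ parabolically by $1/\ell_i$ about $(0,y_i,t_i)$. This divides $T$ and $V$ by $\ep_i$. A subsequence converges to an eternal flow with bounded area ratios. By \eqref{eq:mid} and Lemmas \ref{lem:T} and \ref{lem:lin}(a), its support satisfies
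\[
|T-a|\le Cr^{-1/2}\qquad\text{for }r>\Lambda_1,
\]
uniformly in $y$ and $t$.

Let $K$ be the closure of the projection of this support to $\R^8$, intersected with a large ball $\overline B_\rho$. Put $K_0=K\cap\partial B_\rho$. By (B1), each $x\in K$ lies under a point of the support of some limit of translates of the flow in $(y,t)$. Such a limit still projects into the same closed set. So (B2) verifies the hypothesis of Lemma \ref{lem:mp}, and $|T-a|\le C\rho^{-1/2}$ on $K$. Letting $\rho\to\infty$, we conclude that the eternal flow is supported in $H_a\times\R^k$.

This proves (a) when $|x_i|/\ell_i$ is bounded. When $|x_i|/\ell_i\to\infty$, it follows from \eqref{eq:mid} and Lemma \ref{lem:T}, or from smooth convergence if $X$ is off the axis. Finally, (b) follows from Step 2 and the derivative bounds in \eqref{eq:graph}.
\end{proof}

\begin{cor}[Contraction]\label{cor:con}
Let $\mu^i$ be controlled by $\ep_i$ on $\R$, and suppose that
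\begin{equation}\label{eq:back}
\limsup_{i\to\infty}E^i_{\Id}(-s)/\ep_i\le Ce^{s/6}\qquad\text{for all }s\ge0.
\end{equation}
Then the linearized limit satisfies $v(\tau)\in\cV$. If $v(0)=0$, then $E^i_{\Id}(0)=o(\ep_i)$.
\end{cor}

\begin{proof}
The first assertion is Lemma \ref{lem:lin}(c). Suppose $v(0)=0$. By Proposition \ref{prop:axis}(a), $|T|=o(\ep_i)$ on $M^i_0\cap B_\rho$ for every fixed $\rho$. Outside $B_\rho$ we apply Proposition \ref{prop:ext} from time $-s$. Since $D(0)^{-1}=e^{-s/2}D(-s)^{-1}$, we obtain
\[
\limsup_{i\to\infty}E^i_{\Id}(0)/\ep_i\le Ce^{s/6}\big(e^{3s/2}\rho^{-4}+e^{-s/2}\big).
\]
Let $\rho\to\infty$, and then $s\to\infty$.
\end{proof}

\section{Rigidity inequality for the cylinders}

We first define the low modes of a measure without reference to a graph. Fix an even cutoff function $\chi_0$, supported near $0$ and equal to $1$ on a smaller neighborhood of $0$. For $\xi\in\cV$, put
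\[
f_\xi=\chi_0(\vartheta)\,V\,\xi(r,\omega,y)\,r^{-4}e^{-|X|^2/4}.
\]
Then $|\na^jf_\xi|\le Cr^{-1-j}e^{-|X|^2/5}$ for $j\le2$. If $\Ent(\mu)\le7/4$, a covering argument gives
\begin{equation}\label{eq:tube}
\mu\big(\{r<s,\ |y-y_0|<1\}\big)\le Cs^7\qquad(0<s\le1).
\end{equation}
We can therefore define $A(\mu)\in\cV$ by
\[
\la A(\mu),\xi\ra=\int f_\xi\dd\mu .
\]
Since $|V|\le C|T|$, we have $\|A(R^{-1}\mu(\tau))\|\le CE_R(\tau)$. Denote the orthogonal projections onto $\cV,\cV_+,\cK,\cR$ by $\Pi,\Pi_+,\Pi_\cK,\Pi_\cR$. Applying an isometry of $\bC$ to $\mu$ does not change the norms of the three components of $A(\mu)$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For a controlled sequence and a fixed $\Lambda>\Lambda_0$, put
\[
\zeta_i=\chi\Big(\frac r{\Lambda\ell_i\varrho(y)}\Big)\Big(1-\chi\Big(\frac{|X|}{L_i}\Big)\Big).
\]

\begin{lem}\label{lem:mom}
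For a controlled sequence, the following hold locally uniformly in $\tau$.
\begin{enumerate}
\item[\textup{(a)}] $\la A(\mu^i(\tau)),\xi\ra=\la\zeta_iv_i,\xi\ra+O_\Lambda(\ep_i^2L_i)$. In particular, $A(\mu^i(\tau))/\ep_i\to\Pi v(\tau)$.
\item[\textup{(b)}] If $J_i\in\mathfrak{so}(m+1)$ and $|J_i|\le C\ep_i$, then $A(e^{J_i}\mu^i(\tau))=A(\mu^i(\tau))+v_{J_i}+O(\ep_i^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The region $|X|\ge L_i$ contributes less than any power of $\ep_i$. By \eqref{eq:tube}, the region $r\le2\Lambda\ell_i\varrho$ contributes $O_\Lambda(\ell_i^6)=O_\Lambda(\ep_i^2)$. On the graph, the area element is $(1+O(r^{-3}[v_i]))\,r^6\dd r\dd\omega\dd y$. By \eqref{eq:graph}, the resulting error is at most $C\ep_i^2(1+\int_{\ell_i}^1r^{-1}\dd r)$. The last assertion follows by dominated convergence.

(b) Put $g=\na f_\xi\cdot J_iX$. Then $|\na^jg|\le C\ep_ir^{-2-j}e^{-|X|^2/6}$ for $j\le1$. By \eqref{eq:tube} and Fubini's theorem,
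\[
\la A(e^{J_i}\mu^i)-A(\mu^i),\xi\ra=\int_0^1\!\!\int g\dd(e^{sJ_i}\mu^i)\dd s.
\]
On $\bC$ we have $V=0$ and $\na V=r^2n$, so $\int_{\bC}g=\la v_{J_i},\xi\ra$. By \eqref{eq:lip}, the flows $e^{sJ_i}\mu^i$ are controlled by $\ep_i$, uniformly in $s\in[0,1]$. We compare their measures with that of $\bC$ as in (a). The core contributes $O(\ep_i\ell_i^5)$. On the graph, the integrands differ by $O(\ep_i^2r^{-5})$ times a Gaussian factor, and $r^{-5}$ is integrable against $r^6\dd r$.
\end{proof}

We can now compute the obstruction.

\begin{thm}\label{thm:obs}
Let $v$ be the linearized limit of a controlled sequence. For $\xi\in\cV_d$ with $d\le3$, and $\tau_1<\tau_2$ in $I$,
\begin{multline*}
\lim_{i\to\infty}\ep_i^{-4/3}\Big[e^{(d-3)\tau/2}\la A(\mu^i(\tau)),\xi\ra\Big]_{\tau_1}^{\tau_2}\\
=-|\Sigma|\int_{\tau_1}^{\tau_2}e^{(d-3)\tau/2}\int_{\R^k}\beta(v(0,y,\tau))\,\xi(0,y)\,e^{-|y|^2/4}\dd y\dd\tau .
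\end{multline*}
\end{thm}

\begin{proof}
By Lemma \ref{lem:mom}(a), we may replace $\la A,\xi\ra$ by $\la\zeta_iv_i,\xi\ra$ for any fixed $\Lambda$. From \eqref{eq:rmcf} and integration by parts,
\begin{equation}\label{eq:ibp}
\Big(\frac{\mathrm d}{\mathrm d\tau}+\frac{d-3}2\Big)\la\zeta_iv_i,\xi\ra
=\int\zeta_i\xi\,\cN(v_i)\dm+\int(v_i\na\xi-\xi\na v_i)\cdot\na\zeta_i\dm .
\end{equation}
We estimate the right side using \eqref{eq:graph}. The Gaussian weight absorbs all polynomial factors in $|X|$.

The first integral is at most
\[
C\ep_i^2\int_{\Lambda\ell_i}^\infty r^{-3}\dd r\le C\Lambda^{-2}\ep_i^{4/3},
\]
with $C$ independent of $\Lambda$. In the second integral, the region $|X|\ge L_i$ is again negligible. In the remaining region, $\na\zeta_i$ is supported where $r\simeq\Lambda\ell_i\varrho$, and
\[
|\partial_r\zeta_i|\le C/r,\qquad |\na_y\zeta_i|\le C,\qquad |\na\xi|\le C(1+|X|)^2.
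\]
Hence the terms $v_i\na\xi\cdot\na\zeta_i$ and $\xi\na_yv_i\cdot\na_y\zeta_i$ contribute $O(\ep_i\Lambda^2\ell_i^2)=O(\Lambda^2\ep_i^{5/3})$.

The only remaining term is $-\int\xi\,\partial_rv_i\,\partial_r\zeta_i\dm$. We substitute $r=\ell_is$ and divide by $\ep_i\ell_i=\ep_i^{4/3}$. By Proposition \ref{prop:axis}(b) and dominated convergence, the result tends to
\[
-|\Sigma|\int_{\R^k}\xi(0,y)\,e^{-|y|^2/4}\int_0^\infty s^2V_a'(s)\,\partial_s\Big[\chi\Big(\frac s{\Lambda\varrho}\Big)\Big]\dd s\dd y,\qquad a=v(0,y,\tau).
\]
Since $|a|\le C\varrho^2$, the inner integral equals $\beta(a)+O(\varrho^3\Lambda^{-1})$ by \eqref{eq:flux}.

All these bounds are uniform for $\tau\in[\tau_1,\tau_2]$. Multiply \eqref{eq:ibp} by $\ep_i^{-4/3}e^{(d-3)\tau/2}$ and integrate in $\tau$. Letting $i\to\infty$ and then $\Lambda\to\infty$ proves the theorem.
\end{proof}

We convert Theorem \ref{thm:obs} into inequalities at integer times. Consider an admissible flow defined for all $\tau\ge0$, and put
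\[
\ep_j=\max_{0\le l\le j}e^{-(j-l)/6}E(l).
\]
For an ancient flow, we instead take the supremum over all integers $l\le j$, and the condition $j\ge j_0$ below is omitted. We call $j$ a \textbf{record} if $E(j)=\ep_j$. We have $e^{-1/6}\ep_j\le\ep_{j+1}\le C\ep_j$, with equality on the left unless $j+1$ is a record.

Let $R_j^*$ attain the minimum $E(j)$. Choose $J\in\mathfrak p$ with $v_J=-\Pi_\cR A((R_j^*)^{-1}\mu(j))$, and put $R_j=R_j^*e^{-J}$. Then $|J|\le CE(j)$, so $E_{R_j}(j)\le CE(j)$. Define
\[
\alpha_j=\|\Pi_\cK A(R_j^{-1}\mu(j))\|,\qquad \gamma_j=\|\Pi_+A(R_j^{-1}\mu(j))\|.
\]
These measure the neutral and the unstable modes, and they satisfy
\begin{equation}\label{eq:upper}
\alpha_j+\gamma_j\le CE(j).
\end{equation}

\begin{prop}\label{prop:step}
There are positive constants $\delta_*,j_0,c_0,c_1,\eta,C$, depending only on $\bC$, such that the following hold whenever $j\ge j_0$ and $0<\ep_j\le\delta_*$.
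\begin{enumerate}
\item[\textup{(a)}] $\dist(R_j\bC,R_{j+1}\bC)+|\alpha_{j+1}-\alpha_j|\le C\ep_j^{4/3}$ and $\gamma_{j+1}\ge e^{1/2}\gamma_j-C\ep_j^{4/3}$.
\item[\textup{(b)}] If $j$ is a record, then
\begin{equation}\label{eq:dom}
\alpha_j+\gamma_j\ge c_0\ep_j .
\end{equation}
If \eqref{eq:dom} holds at $j$, then it holds at $j+1$.
\item[\textup{(c)}] If \eqref{eq:dom} holds and $\gamma_j\le\eta\alpha_j$, then $\alpha_{j+1}\le\alpha_j-c_1\alpha_j^{4/3}$.
\item[\textup{(d)}] If \eqref{eq:dom} holds and $\gamma_j>\eta\alpha_j$, then $\gamma_{j+1}>\eta\alpha_{j+1}$ and $\gamma_{j+1}\ge e^{1/3}\gamma_j$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by contradiction, along a sequence of flows and integers $j$ with $\ep_j\to0$ and with the length of the past tending to infinity. We suppress the index of the sequence.

By Proposition \ref{prop:ext} and Lemma \ref{lem:two}, $\dist(R_l\bC,R_{l+1}\bC)\le C\ep_l$ for every $l$. Since $\ep_l\le e^{(j-l)/6}\ep_j$ for $l\le j$, summing and using \eqref{eq:lip} gives
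\[
E_{R_j}(l)\le Ce^{(j-l)/6}\ep_j\qquad(l\le j).
\]
So the flows $R_j^{-1}\mu(j+\cdot)$ are controlled by $\ep_j$ on $\R$ and satisfy \eqref{eq:back}. Let $v$ be a linearized limit; it takes values in $\cV$. By Lemma \ref{lem:mom}(b) and the choice of $R_j$,
\begin{equation}\label{eq:gauge}
\Pi_\cR A(R_j^{-1}\mu(j))=O(\ep_j^2).
\end{equation}
In particular, $\Pi_\cR v=0$.

(a) Up to an isometry of $\bC$, we have $R_{j+1}^{-1}=e^JR_j^{-1}$ with $J\in\mathfrak p$ and $|J|\le C\ep_j$. By Lemma \ref{lem:mom}(b),
\begin{equation}\label{eq:next}
A(R_{j+1}^{-1}\mu(j+1))=A(R_j^{-1}\mu(j+1))+v_J+O(\ep_j^2).
\end{equation}
By Theorem \ref{thm:obs}, the $\cV_d$-component of $A(R_j^{-1}\mu(j+1))$ is $e^{(3-d)/2}$ times that of $A(R_j^{-1}\mu(j))$, up to $O(\ep_j^{4/3})$. Projecting \eqref{eq:next} to $\cK$ and $\cV_+$ gives the estimates for $\alpha_{j+1}$ and $\gamma_{j+1}$. Projecting to $\cR$, and using \eqref{eq:gauge} at $j$ and $j+1$, gives $|J|=O(\ep_j^{4/3})$.

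(b) If $\alpha_j+\gamma_j=o(\ep_j)$, then $v(0)=0$ by Lemma \ref{lem:mom}(a). Corollary \ref{cor:con} gives $E(j)=o(\ep_j)$, so $j$ is not a record. This proves the first assertion for some $c_0>0$.

Now suppose that \eqref{eq:dom} holds at $j$, and decrease $\delta_*$. If $j+1$ is a record, the first assertion applies to it. Otherwise, (a) gives
\[
\alpha_{j+1}+\gamma_{j+1}\ge(c_0-C\delta_*^{1/3})\ep_j\ge c_0e^{-1/6}\ep_j=c_0\ep_{j+1}.
\]

(c) Suppose that \eqref{eq:dom} holds and $\gamma_j=o(\alpha_j)$. Then $v$ is a time-independent element $\xi\in\cK$ with $\|\xi\|\ge c_0$, and $\Pi_\cK A(R_j^{-1}\mu(j))/\ep_j\to\xi$. By \eqref{eq:next} and Theorem \ref{thm:obs},
\[
\lim\frac{\alpha_{j+1}-\alpha_j}{\ep_j^{4/3}}=-\frac{|\Sigma|}{\|\xi\|}\int_{\R^k}\beta(\xi(0,y))\,\xi(0,y)\,e^{-|y|^2/4}\dd y .
\]
This limit is negative by \eqref{eq:pos}. Since $\alpha_j\simeq\ep_j$, assertion (c) holds for some $\eta,c_1>0$.

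(d) In this case $\ep_j\le C\gamma_j$. By (a), $\gamma_{j+1}\ge(e^{1/2}-C\delta_*^{1/3})\gamma_j$ and $\eta\alpha_{j+1}\le(1+C\delta_*^{1/3})\gamma_j$. It suffices to decrease $\delta_*$ once more.
\end{proof}

\section{Proof of the main theorem}

We begin with the rigidity of self-shrinkers. A self-shrinker generates a self-similar Brakke flow for $t<0$, which is unit-regular by Allard's theorem. For this flow $D=\infty$, and $E$ does not depend on $\tau$.

\begin{prop}\label{prop:rigid}
There is $\delta_1>0$ such that a nonzero self-shrinker with $\Ent\le7/4$ and $E\le\delta_1$ is a rotation of $|\bC|$.
\end{prop}

\begin{proof}
Suppose $0<E\le\delta_1\le\delta_*$. Every $j$ is a record. We may take $R_j$ independent of $j$, so that $\alpha_j$ and $\gamma_j$ are constant. By Proposition \ref{prop:step}(b), inequality \eqref{eq:dom} holds. Then either (c) or (d) applies, and each contradicts the constancy. Hence $E=0$. The shrinker is therefore supported in a rotation of $\bC$, and its multiplicity is one by the constancy theorem and the entropy bound.
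\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $Z_i$ be self-shrinkers converging to $|\bC|$. The local area estimate for the associated flows \cite{Eck} bounds the mass of $\sqrt{-t}\,Z_i$ in $B_1$, for $-1\le t<0$, by a multiple of the mass of $Z_i$ in a fixed ball. Thus $\|Z_i\|(B_\rho)\le C\rho^m$ for $\rho\ge1$, and the Gaussian areas of $Z_i$ converge to $\Theta$. By the monotonicity formula, the entropy of a shrinker equals its Gaussian area. So $\Ent(Z_i)\le7/4$ for large $i$. By (B1), $E\to0$, and Proposition \ref{prop:rigid} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
\textbf{Step 1: localization.} Fix a small $\rho_0>0$. The quantity
\[
\Phi_{X_0,t_0}(t)=\int\frac{e^{-|X-X_0|^2/4(t_0-t)}}{(4\pi(t_0-t))^{m/2}}\Big(1-\frac{|X-X_0|^2+2m(t-t_0)}{\rho_0^2}\Big)_+^3\dd\mu_t
\]
is nonincreasing in $t<t_0$ \cite{Eck}. Since $\Theta<3/2$, there is $t_1<0$ with $\Phi_{0,0}(t_1)<3/2$. By continuity, $\Phi_{X_0,t_0}(t_1)<3/2$ for all $(X_0,t_0)$ near $(0,0)$.

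Restrict the flow to a small ball $B_{D_0}$ and to times near $0$. The preceding bound shows that its Gaussian integrals with centers in $\overline B_{D_0}$ and scales $s\le s_0$ are at most $7/4$. Here $s_0>0$ does not depend on $D_0$. Those with $s\ge s_0$ are at most $CD_0^ms_0^{-m/2}$. Moving a center to the nearest point of $\overline B_{D_0}$ only increases the integral. Hence the restricted flow is admissible for small $D_0$. Since $D_0<\infty$, its excess is positive.

\textbf{Step 2: the excess tends to zero.} By hypothesis and Proposition \ref{prop:ext}, $\liminf_{j\to\infty}E(j)=0$. Suppose that $E(j)$ does not tend to zero. Then, for every small $\delta>0$, there are $j_i\to\infty$ with
\[
E(j_i-1)\le\delta<E(j_i).
\]
A subsequence of the flows $\mu(j_i+\cdot)$ converges to a tangent flow, which is generated by a self-shrinker with $\Ent\le7/4$. By (B1) and Proposition \ref{prop:ext}, this shrinker satisfies $\delta\le E\le C\delta$. For small $\delta$, this contradicts Proposition \ref{prop:rigid}. Hence $E\to0$. After translating $\tau$, we may assume that $\ep_j\le\delta_*$ for all $j\ge0$.

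\textbf{Step 3: the two alternatives.} If there is no record $j\ge j_0$, then $\ep_j\le Ce^{-j/6}$.

Otherwise, \eqref{eq:dom} holds for all large $j$. If $\gamma_j>\eta\alpha_j$ for one such $j$, then Proposition \ref{prop:step}(d) makes $\gamma_j$ unbounded, contrary to \eqref{eq:upper}. So $\gamma_j\le\eta\alpha_j$, and $\alpha_j\simeq E(j)\simeq\ep_j$. By parts (a) and (c),
\[
c_1\alpha_j^{4/3}\le\alpha_j-\alpha_{j+1}\le C\alpha_j^{4/3}.
\]
Thus $\alpha_{j+1}^{-1/3}-\alpha_j^{-1/3}\simeq1$. It follows that $\ep_j\simeq j^{-3}$ and, by Proposition \ref{prop:ext}, $E(\tau)\simeq\tau^{-3}$.

In both cases $\sum_j\ep_j^{4/3}<\infty$, so the cones $R_j\bC$ converge by Proposition \ref{prop:step}(a). By hypothesis, the limit is $\bC$. Hence \eqref{eq:lip} gives
\[
E_{\Id}(j)\le C\ep_j+C\sum_{l\ge j}\ep_l^{4/3}.
\]
Consequently, $E_{\Id}(\tau)\le Ce^{-\tau/6}$ in the first case and $E_{\Id}(\tau)\le C\tau^{-3}$ in the second. Every tangent flow is therefore $|\bC|$. The upper bounds in (i) and (ii) follow from $d\le CE_{\Id}$.

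\textbf{Step 4: the lower bound.} In the second case, suppose that $\tau_i^3d(\tau_i)\to0$ for some $\tau_i\to\infty$. The flows $\mu(\tau_i+\cdot)$ are controlled by $\tau_i^{-3}$ on $\R$ and satisfy \eqref{eq:back}. Their linearized limit $v(0)\in\cV$ is analytic on the regular part of $\bC$ and vanishes on an open set. So $v(0)=0$, and Corollary \ref{cor:con} gives $E(\tau_i)=o(\tau_i^{-3})$. This contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
By the monotonicity formula, $\Ent(\mu_t)\le\Theta$, so the flow is admissible with $D=\infty$. As in Step 2 above, $E(j)\to0$, and hence $\ep_j\to0$, as $j\to-\infty$. If $\ep_j=0$ for some $j$, the flow is supported in a fixed cone by Proposition \ref{prop:ext}, and we are done.

Otherwise, the supremum defining each $\ep_j$ is attained, and it is attained at a record. Thus \eqref{eq:dom} holds for all sufficiently negative $j$. Suppose that $\gamma_j\le\eta\alpha_j$ for arbitrarily negative $j$. By Proposition \ref{prop:step}(d), this then holds for all sufficiently negative $j$. By (c), the positive sequence $\alpha_j$ is decreasing in $j$ there. This is impossible, since $\alpha_j\to0$ as $j\to-\infty$.

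So (d) applies for all sufficiently negative $j$, and $\ep_j\le C\gamma_j\le Ce^{j/3}$. Summing (a) shows that $R_j\bC$ converges to $\bC$ as $j\to-\infty$, and that $E_{\Id}(\tau)\le Ce^{\tau/3}$.
\end{proof}

\section{Optimality of the rate}

In this section we prove Theorem \ref{thm:C}. By taking products with $\R^{k-2}$ and applying Theorem \ref{thm:B}, it suffices to treat $k=2$. We identify $\R^2$ with $\mathbb C$ and put
\[
P(y)=\operatorname{Im}y^3,\qquad \mathcal S=\{0<\arg y<\pi/3\},\qquad \Omega=B_1\cap(\R^8\times\mathcal S).
\]
The domain $\Omega$ is convex. Let $\mathsf D$ be the group of order six generated by the reflections in the three lines $\{P=0\}$. Let $G_0=SO(4)\times SO(4)$, and let $\iota(x',x'')=(x'',x')$. Define $G$ to be the group of maps
\[
(x,y)\mapsto(hx,\varsigma y),\qquad \varsigma\in\mathsf D,
\]
where $h\in G_0$ if $\varsigma$ is a rotation, and $h\in G_0\iota$ if $\varsigma$ is a reflection. The group $G$ preserves $\bC$, and the elements lying over reflections change the signs of $T$ and $V$.

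\begin{lem}\label{lem:sym}
For every small $\delta>0$ there is $\delta'>0$ with the following property. If a $G$-invariant admissible flow satisfies $E_{\Id}(0)\le\delta'$, then $E_{\Id}(\tau)\le\delta$ for all $\tau\ge0$. Moreover, $\bC$ is its unique tangent flow at $(0,0)$.
\end{lem}

\begin{proof}
We first record two consequences of the symmetry.

The function $A(\mu(\tau))$ is $G_0$-invariant, so it is a polynomial in $r^2$ and $y$. It is odd under the three reflections, so it is divisible by $P$. Since the elements of $\cV_+$ have degree at most two in $y$, we get $\Pi_+A(\mu(\tau))=0$.

Next, suppose that $E_{\Id}(\tau)$ is small. By Lemma \ref{lem:two}, a cone attaining $E(\tau)$ has the form $e^J\bC$ with $J\in\mathfrak p$ small. For $g\in G_0$, the cone $ge^J\bC=e^{\operatorname{Ad}_gJ}\bC$ also attains $E(\tau)$. So $|\operatorname{Ad}_gJ-J|\le CE(\tau)$, again by Lemma \ref{lem:two}. The group $G_0$ has no nonzero fixed vector in $\mathfrak p\cong\cR$. Averaging over $G_0$ therefore gives $|J|\le CE(\tau)$, and hence
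\begin{equation}\label{eq:sym}
E_{\Id}(\tau)\le CE(\tau).
\end{equation}

We may assume $E(0)>0$, since otherwise the flow is supported in $\bC$. Fix a small $\delta_2>0$. Let $j_2$ be any integer such that $E_{\Id}(j)\le\delta_2$ for all $0\le j<j_2$. Then $\ep_j\le C\delta_2\le\delta_*$ for $j\le j_2$. For $j_0\le j\le j_2$, the cone $R_j\bC$ lies within $C\ep_j$ of $\bC$. So Lemma \ref{lem:mom}(b) and the first observation give $\gamma_j\le C\ep_j^2$, after increasing $j_0$ if necessary.

If there is no record in $[j_0,j_2]$, then $\ep_{j_2}\le C\delta'$. Otherwise, let $j_1$ be the first one, so that $\ep_{j_1}\le C\delta'$. On $[j_1,j_2]$, inequality \eqref{eq:dom} holds, and hence $\gamma_j\le\eta\alpha_j$. By Proposition \ref{prop:step}(c),
\[
\ep_{j_2}\le C\alpha_{j_2}\le C\alpha_{j_1}\le C\delta'.
\]
In either case $E_{\Id}(j_2)\le C\delta'$ by \eqref{eq:sym}, with $C$ independent of $j_2$. If $C\delta'\le\delta_2$, induction gives this bound for all integers. Proposition \ref{prop:ext} extends it to all $\tau\ge0$.

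Finally, Step 3 in the proof of Theorem \ref{thm:B} shows that $E\to0$. By \eqref{eq:sym}, $E_{\Id}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
\textbf{Step 1: a Plateau problem in the wedge.} Choose a smooth function $\psi_0(r,y)\ge0$, compactly supported in $\{r>0,\ y\in\mathcal S\}$, which is positive at some point $X_*\in\bC\cap\partial B_1$. For small $\ep>0$, let $\Gamma_\ep$ be the boundary of the oriented graph of $\ep\psi_0$ over $\bC\cap\Omega$. It consists of a part in $\partial B_1$ and two faces $(\cC\times\text{ray})\cap B_1$. On its support, $0\le T\le C\ep$.

Let $S_\ep$ minimize mass among the $G_0$-invariant integral currents with boundary $\Gamma_\ep$. The nearest point projection onto $\overline\Omega$ is equivariant and does not increase mass. Hence a minimizer exists and can be taken with support in $\overline\Omega$. By averaging vector fields over $G_0$, we see that the varifold $|S_\ep|$ is stationary away from $\spt\Gamma_\ep$. We apply Lemma \ref{lem:mp} to the projections of $\spt S_\ep$ and $\spt\Gamma_\ep$ to $\R^8$, and obtain
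\begin{equation}\label{eq:trap}
0\le T\le C\ep\qquad\text{on }\spt S_\ep .
\end{equation}
As $\ep\to0$, every limit current is supported in $\bC\cap\overline\Omega$ and has the same boundary as $\bC\cap\Omega$. It therefore equals $\bC\cap\Omega$. The masses converge, by comparison with the graph of $\ep\psi_0$. So $|S_\ep|\to|\bC\cap\Omega|$ as varifolds.

\textbf{Step 2: reflection.} Let $Z_\ep$ be the sum of the six images of $|S_\ep|$ under $G/G_0$. This is a $G$-invariant integral varifold which agrees with $|S_\ep|$ in $\Omega$. Its support contains $0$, and $Z_\ep\to|\bC|$ in $B_1$.

We claim that $Z_\ep$ is stationary in $B_1$. By averaging, it suffices to test with $G$-invariant vector fields $Y$ compactly supported in $B_1$. Let $\varsigma\in\mathsf D$ be a reflection. The points fixed by some element of $G$ over $\varsigma$ form exactly the set $\cC\times\{y:\varsigma y=y\}$. The flow of $Y$ commutes with $G$, so it preserves this set for each $\varsigma$. It therefore preserves the current $\Gamma_\ep$, and it carries $S_\ep$ to competitors. Hence $\delta Z_\ep(Y)=6\,\delta|S_\ep|(Y)=0$, which proves the claim.

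By the monotonicity formula, the restriction of $Z_\ep$ to $B_{1/4}$ has all area ratios at most $\Theta+o(1)$. So it is an admissible static flow for small $\ep$. Given a small $\delta$, take $\delta'$ from Lemma \ref{lem:sym}. We first choose $\tau_0$ large, and then $\ep$ small, so that $E_{\Id}(\tau_0)\le\delta'$. The lemma shows that $E_{\Id}(\tau)\le\delta$ for all $\tau\ge\tau_0$, and that $|\bC|$ is the tangent cone of $Z_\ep$ at $0$. It remains to exclude alternative (i) of Theorem \ref{thm:B}.

\textbf{Step 3: a subsolution.} We regard functions of $(r,y)$ as $O(3)$-invariant functions on $\R^3\times\R^2=\R^5$, where $\cL_0=\Delta$. The domain $S^4\cap\{y\in\mathcal S\}$ has first Dirichlet eigenvalue $18$, with eigenfunction $P$. The set $\{r=0\}$ has codimension three, and hence zero capacity. So there is a smooth, connected, $O(3)$-invariant domain
\[
\mathcal D\Subset S^4\cap\{r>0,\ y\in\mathcal S\}
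\]
whose first eigenvalue $\lambda$ is less than $\bar\lambda=\frac{13}4\cdot\frac{25}4$. Let $\phi>0$ be its first eigenfunction, and put $\psi=|X|^{13/4}(\phi+\theta\phi^2)$. Then
\[
\Delta\psi=|X|^{5/4}\Big((\bar\lambda-\lambda)\phi+\theta\big(2|\na\phi|^2+(\bar\lambda-2\lambda)\phi^2\big)\Big).
\]
For small $\theta>0$, the Hopf lemma gives $\Delta\psi\ge c|X|^{5/4}$ on the cone $\widehat{\mathcal D}$ over $\overline{\mathcal D}$. Also, $\Delta|X|^{-1}=-2|X|^{-3}$. The domain $\mathcal D$ and the function $\psi$ are fixed before $\delta$ is chosen.

\textbf{Step 4: the lower bound.} Put $\rho_0=e^{-(\tau_0+1)/2}$. By Lemma \ref{lem:graph}, $Z_\ep$ is the graph of a function $v(r,y)$ over $\widehat{\mathcal D}\cap\{0<|X|\le\rho_0\}$, and $r^{-3}[v]$ is as small as we like if $\delta$ is small. By \eqref{eq:trap}, $v\ge0$. We can write the minimal surface equation as a linear elliptic equation $\cL'v=0$, where the coefficients of $\cL'$ are close to those of $\Delta$ in the scale-invariant sense. For small $\delta$, we then have
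\[
\cL'\psi>0,\qquad \cL'|X|^{-1}<0.
\]

We claim that $v>0$ on $\widehat{\mathcal D}\cap\{|X|=\rho_0\}$ if $\ep$ is small. By Step 1 and Allard's interior and boundary regularity theorems \cite{All72,All75}, $S_\ep$ is a graph over a fixed connected region of $\bC\cap\Omega$ that contains this set and reaches the boundary at $X_*$. The graph function is nonnegative, and it equals $\ep\psi_0>0$ at $X_*$. The claim follows from the strong maximum principle.

Choose $c>0$ with $c\psi\le v$ on $\{|X|=\rho_0\}$. The function $|X|(c\psi-v)$ is nonpositive on the boundary of $\widehat{\mathcal D}\cap B_{\rho_0}$ and tends to zero at the origin. Suppose it had a positive maximum $s$. Then $c\psi-v-s|X|^{-1}$ would attain the maximum value zero at an interior point, although its image under $\cL'$ is positive. This is impossible. Hence $v\ge c\psi$.

It follows that $v\ge c'|X|^{13/4}$ along each interior ray of $\widehat{\mathcal D}$ near the origin, with $c'>0$ depending on the ray. Since $d(\tau)$ is measured at the length scale $e^{-\tau/2}$, we obtain $d(\tau)\ge c''e^{-\tau/8}$ for all large $\tau$. So alternative (i) fails, and (ii) holds.
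\end{proof}

\end{document}
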